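\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Ladders of linear forms and a truncated second main theorem for moving hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a second main theorem for a holomorphic curve in $\mathbb P^n$ and $q$ slowly moving hyperplanes. It has the optimal coefficient $q-n-1$, and zeros are counted with multiplicity at most $n(n+1)/2$. For $n=1$ this is Yamanoi's theorem on small functions. For $n\ge2$, earlier results had either a smaller coefficient or a truncation level depending on the hyperplanes and on the error. The proof involves a structure resembling the ladder equations for multiple orthogonal polynomials. After rescaling at the maximum of a suitable potential, a large space of linear forms splits into rungs, each governed by a differential system of size at most $n+1$.

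\vspace{2mm}\textbf{Keywords:} Holomorphic curves, moving targets, truncated counting functions, ladder equations, type I linear forms.
\end{abstract}

\section{Introduction}

\subsection{Holomorphic curves and moving hyperplanes}

Let $f=(f_0,\ldots,f_n)$, $n\ge1$, be a vector of entire functions without common zeros, viewed as a curve in $\mathbb P^n$. We write $\av{u}_r$ for the mean of $u$ over the circle $|z|=r$. The characteristic of $f$ is
\[
T(r)=\av{\log\|f\|}_r,\qquad \|f\|=\max_k|f_k|.
\]
Throughout, $f$ is \emph{transcendental}, that is, $\log r=o(T(r))$. For a real function $d$ on $\C$ with discrete support, and for a meromorphic function $g\not\equiv0$, put
\[
N(r,d)=\sum_{|p|<r}d(p)\log\frac{r}{\max(|p|,1)},\qquad
N^{[k]}(r,g)=N\bigl(r,\min(k,\ord^+g)\bigr).
\]
Here $\ord_pg$ is the order of $g$ at $p$ and $\ord^+$ is its positive part. Jensen's formula reads $N(r,\ord g)=\av{\log|g|}_r+O(1)$.

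A meromorphic function $A$ is \emph{small} if its Nevanlinna characteristic satisfies $T(r,A)=o(T(r))$. The small functions form a field. If $E=\sum A_kf_k\not\equiv0$ has small coefficients, then
\begin{equation}\label{basic}
\av{\log|E|}_r\le(1+o(1))T(r),\qquad N(r,\ord^+E)\le(1+o(1))T(r),
\end{equation}
and the quotient of two such functions has characteristic $O(T(r))$.

A \emph{moving hyperplane} is a nonzero vector $a_j=(a_{j0},\ldots,a_{jn})$ of small functions. Given $a_1,\ldots,a_q$, let $\cK$ be the field generated by $\C$ and the $a_{jk}$, and put
\[
F_j=a_{j0}f_0+\cdots+a_{jn}f_n .
\]
The hyperplanes are in \emph{general position} if any $n+1$ of them are linearly independent over $\cK$. The curve is \emph{nondegenerate} if $f_0,\ldots,f_n$ are linearly independent over $\cK$.

\subsection{Second main theorems}

For constant hyperplanes in general position and a nondegenerate curve, Cartan \cite{Car} proved that, for every $\varepsilon>0$,
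\begin{equation}\label{cartan}
(q-n-1-\varepsilon)T(r)\le\sum_{j=1}^qN^{[n]}(r,F_j)
\end{equation}
outside a set of finite measure. The case $n=1$ is due to Nevanlinna, who asked whether the constants can be replaced by small functions. Osgood \cite{Osg} and Steinmetz \cite{Ste} did this without truncation of the multiplicities. Yamanoi \cite{Yam} obtained the truncated inequality, using Ahlfors' theory of covering surfaces and moduli of pointed rational curves.

For $n\ge2$ there are two kinds of results. Those of the first kind keep the coefficient $q-n-1$. Ru and Stoll \cite{RS} proved the untruncated inequality, and Steinmetz's method also gives a truncation level which depends on $\varepsilon$ and on the hyperplanes; see \cite{DT}. Those of the second kind keep the level $n$ but lose a factor in the coefficient, as in the work of Ru and Wang \cite{RW} and in the inequality of Thai and Quang \cite{TQ},
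\begin{equation}\label{TQ}
\Bigl(\frac{q}{n+2}-\varepsilon\Bigr)T(r)\le\sum_{j=1}^qN^{[n]}(r,F_j),\qquad q\ge n+2 .
\end{equation}
To our knowledge it has remained open, for every $n\ge2$, whether the coefficient $q-n-1$ is compatible with any truncation level depending on $n$ alone. We show that it is.

\subsection{Ladder equations and type I linear forms}

Expressions $\sum A_kf_k$, with the $A_k$ taken from a large finite-dimensional space, are the type I linear forms of Hermite--Pad\'e approximation. Filipuk, Van Assche and Zhang \cite{FVZ} showed that the multiple orthogonal polynomials for $n$ weights satisfy ladder equations. The polynomials at neighboring multi-indices solve a system $Y'=NY$ of size $n+1$, however large their degrees are. A related scalar equation for type I forms is studied in \cite{MRS}. Thus a large space of forms is organized as a ladder, and only one rung, of dimension $n+1$, needs to be differentiated.

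Steinmetz's method takes the Wronskian of the whole space of forms, and this is why its truncation level is large. Our proof differentiates only spaces of dimension at most $n+1$. For general $f$ and general small coefficients we have no exact ladder equation, so none of the formulas of \cite{FVZ} can be applied directly. A structure resembling a ladder appears in a scaling limit in which the small functions become constants.

\section{Statement of the results}

\subsection{The second main theorem for moving hyperplanes}

We write $c_n=n(n+1)/2$.

\begin{theorem}\label{main}
Let $f$ be a transcendental curve and let $a_1,\ldots,a_q$, $q\ge n+1$, be moving hyperplanes in general position. Suppose that $f$ is nondegenerate. Then for every $\varepsilon>0$,
\begin{equation}\label{smt}
(q-n-1-\varepsilon)\,T(r)\le N^{[c_n]}(r,F_1F_2\cdots F_q)
\end{equation}
for all $r>1$ outside a set of finite Lebesgue measure.
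\end{theorem}

The truncation in \eqref{smt} is applied to the product, so each point is counted at most $c_n$ times in all. The constant $c_n$ is the one that appears in the theorems of Brownawell and Masser \cite{BM} and Voloch \cite{Vol} on equations with constant coefficients. Since $\min(c_n,x)\le\frac{n+1}2\min(n,x)$ for $x\ge0$, we obtain the following at once.

\begin{corollary}\label{cor}
Under the same assumptions, outside a set of finite measure,
\[
(q-n-1-\varepsilon)T(r)\le\sum_{j=1}^qN^{[c_n]}(r,F_j)\le\frac{n+1}2\sum_{j=1}^qN^{[n]}(r,F_j).
\]
In particular, the truncated defects $\delta_j=1-\limsup_{r\to\infty}N^{[c_n]}(r,F_j)/T(r)$ satisfy $\sum_j\delta_j\le n+1$.
\end{corollary}

At level $n$ this improves the slope in $q$ from $1/(n+2)$ in \eqref{TQ} to $2/(n+1)$. We do not prove \eqref{cartan} itself for moving hyperplanes when $n\ge2$: with the optimal coefficient, our level is $c_n$ and not $n$.

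\subsection{An inequality for spaces of linear forms}

For a finite set $\cG$ of nonzero meromorphic functions, define
\[
\Theta_\cG(z)=\min_\beta\sum_{E\in\beta}\log|E(z)|,\qquad
\omega_\cG(p)=\max_\beta\sum_{E\in\beta}\ord_pE,
\]
where $\beta$ runs through the subsets of $\cG$ that are bases of its span over $\C$. Theorem \ref{main} is a consequence of the next result.

\begin{theorem}\label{forms}
Let $f$ be transcendental and let $L$ be a finite-dimensional complex vector space of small functions with $1\in L$. Put
\[
\cL=\{A_0f_0+\cdots+A_nf_n: A_k\in L\},\qquad M=\dim_\C\cL .
\]
Let $\cH\subset\cL\setminus\{0\}$ be a finite spanning set. Then for every $\varepsilon>0$,
\begin{equation}\label{formsineq}
N\Bigl(r,\bigl(\omega_\cH-\tfrac12nM\bigr)^+\Bigr)\le\av{\Theta_\cH}_r+\varepsilon T(r)
\end{equation}
outside a set of finite measure.
\end{theorem}

The Wronskian of $\cL$ gives \eqref{formsineq} with $\frac12(M-1)M$ in place of $\frac12nM$. So the theorem replaces the dimension of the space by the size $n+1$ of a rung.

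\subsection{Outline of the paper}

Section \ref{sec:forms} proves Theorem \ref{forms} by means of a maximum principle. Section \ref{sec:main} deduces Theorem \ref{main} by Steinmetz's argument, and Section \ref{sec:ex} contains examples. We do not use Yamanoi's theorem.

Several tools are adapted from earlier work. The study of a maximum point follows Ahlfors \cite{Ahl}, and the rescaling follows Zalcman \cite{Zal}. Limits of subharmonic functions were applied to second main theorems by Eremenko and Sodin \cite{ES}, and ordered values like our $\lambda_k$ occur in \cite{Ere}. The optimization over bases is used by Vojta \cite{Voj}. The choice of a subspace of maximal slope comes from Faltings and W\"ustholz \cite{FW}.

\section{Proof of Theorem \ref{forms}}\label{sec:forms}

\subsection{Wronskians in the disk and in the plane}

We begin with Cartan's estimate for a single rung. Let $R\in\{1,\infty\}$, and put $\ell(t)=-\log(1-t)$ if $R=1$ and $\ell(t)=0$ if $R=\infty$. Let $t_0>0$, let $\tau:[t_0,R)\to[2,\infty)$ be continuous and nondecreasing, and set $\sigma=\tau+\ell$. Put
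\[
t'=t+\frac{1-t}{e\sigma(t)}\quad(R=1),\qquad t'=t+\frac1{\sigma(t)}\quad(R=\infty).
\]
We call $t$ \emph{regular} if $\sigma(t')\le2\sigma(t)$. By Borel's lemma \cite[Lemma 2.4]{Hay}, the remaining $t$ form a set of finite measure for $dt/(1-t)$, respectively $dt$.

We use the Gol'dberg--Grinshtein estimate (\cite{GG}, \cite[\S3.2]{CY}). If $u\not\equiv0$ is meromorphic in $|w|<R$, then
\begin{equation}\label{GG}
\av{|u'/u|^{1/2}}_t\le C_u\Bigl(\frac{T(s,u)+1}{s-t}\Bigr)^{1/2},\qquad t_0\le t<s<R,\quad s-t\le1 .
\end{equation}

\begin{lemma}\label{wr}
Let $\cG$ be a finite set of nonzero holomorphic functions in $|w|<R$ spanning a space of dimension $d$. Suppose that $\av{\max_{g\in\cG}\log|g|}_t\le\tau(t)+O(1)$. Then, for regular $t$,
\[
\av{\Theta_\cG}_t\ge-\binom d2\ell(t)-O(\log\sigma(t)).
\]
\end{lemma}

\begin{proof}
Fix $g_0\in\cG$. Each quotient $u=g/g_0$, $g\in\cG$, satisfies $T(t,u)\le\tau(t)+O(1)$. Divide $[t,t']$ into $d$ equal parts, and apply \eqref{GG} and the inequality $T(s,u')\le2T(s,u)+m(s,u'/u)+O(1)$ successively at the division points. This gives
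\[
\av{|u^{(l+1)}/u^{(l)}|^{1/2}}_t=O\Bigl(\bigl(\sigma(t)/(t'-t)\bigr)^{1/2}\Bigr)
\]
for all $l<d$ with $u^{(l)}\not\equiv0$. Let $\Gamma$ be the maximum of $1$ and all these $|u^{(l+1)}/u^{(l)}|$. By concavity of the logarithm, $\av{\log\Gamma}_t\le\ell(t)+O(\log\sigma(t))$.

Let $Y_\beta$ be the Wronskian matrix of a basis $\beta\subset\cG$. A change of basis multiplies it on the right by a constant matrix. Hence all the $Y_\beta$ solve the same system $Y'=NY$, and their determinants are constant multiples of one holomorphic function $D\not\equiv0$. Dividing the basis by $g_0$ and expanding, we find
\[
|\det Y_\beta|\le d!\,\Gamma^{\binom d2}\prod_{g\in\beta}|g| .
\]
Thus $\Theta_\cG\ge\log|D|-\binom d2\log\Gamma-O(1)$. Finally, $\av{\log|D|}_t$ is bounded below for $t\ge t_0$.
\end{proof}

\subsection{A maximum principle}\label{sec:setup}

Enlarging $\cH$ only strengthens \eqref{formsineq}. After renumbering, we may therefore assume that $f_0\not\equiv0$ and $f_0\in\cH$.

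For a finite spanning set $\cG\subset\cL\setminus\{0\}$ and $1\le k\le M$, let $\lambda_k(\cG;z)$ be the least $x$ such that the elements $E\in\cG$ with $\log|E(z)|\le x$ span a space of dimension at least $k$. Choosing a basis greedily shows that
\[
\Theta_\cG=\lambda_1(\cG)+\cdots+\lambda_M(\cG).
\]

Fix a rational number $\kappa\in(0,1)$ and an integer $m\ge2c_nM^3/\kappa$. We define finite sets $\cH=\cH_0\subset\cH_1\subset\cdots\subset\cH_m$ as follows. The \emph{$i$-type} of a subspace $W\subset\cL$ is the list of the numbers $\dim(W\cap V)$, where $V$ runs through the spans of the subsets of $\cH_i$. There are finitely many $i$-types. Choose one subspace of each $i$-type, and form $\cH_{i+1}$ by adding to $\cH_i$ a basis of every chosen subspace.

Let $\Pi$ be the product of all elements of $\cH_m$ and all differences of two distinct elements of $\cH_m$. Let $\kappa'$ be $\kappa$ divided by the number of these factors. With $B=2c_n+1$, define
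\begin{equation}\label{U}
U=\frac1m\sum_{i=0}^{m-1}\Theta_{\cH_i}+\kappa\sum_{k=1}^MB^k\lambda_k(\cH_m)+\kappa'\log|\Pi| .
\end{equation}
Put
\[
\gamma_1=\tfrac12nM+\kappa(B^M+3).
\]
Choose an \emph{irrational} number $\gamma\in(\gamma_1-\kappa,\gamma_1)$ and an integer $k_0>\gamma/\kappa'$. Let $Q$ be a common denominator of $1/m$, $\kappa$, $\kappa'$ and $\gamma_1$.

Any $n+2$ elements of $\cH_m$ satisfy a nontrivial linear relation with small coefficients. Fix one relation for each such set. Let $\mathcal C$ be the finite set of nonconstant quotients of two nonzero coefficients of the same relation.

Finally, for a nonempty finite set $S\subset\C$, let $\rho_S(z)$ be the least radius of a closed disk centered at $z$ that contains either a point of $S$ or at least $k_0$ zeros of $\Pi$, counted with multiplicity. The function $\rho_S$ is $1$-Lipschitz.

\begin{proposition}\label{maxp}
There exist a finite set $X\subset\C$ and a number $R_0>1$ with the following property. Let $S$ be a nonempty finite set, let $Z:S\to Q^{-1}\mathbb Z$, and let $z_0$ satisfy $\rho_S(z_0)>0$ and $\Pi(z_0)\ne0$. Let $h$ be harmonic in the disk $\Delta=\{|z-z_0|<R_0\rho_S(z_0)\}$. Suppose that $S$ contains every point of $\Delta$ at which an element of $L$ has a pole or an element of $\mathcal C$ takes a value in $X$. Then
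\[
\Psi(z)=U(z)-\gamma\log\rho_S(z)-\sum_{p\in S}Z(p)\log|z-p|-h(z)
\]
takes a value greater than $\Psi(z_0)$ somewhere in $\Delta\cap\{\rho_S>0\}$.
\end{proposition}

\subsection{Proof of Proposition \ref{maxp}}

Let $X_1\subset X_2\subset\cdots$ be finite sets with at least three points whose union is dense in $\C$. If the proposition is false, then for every $\nu\ge2$ there is a counterexample $(S_\nu,Z_\nu,z_\nu,h_\nu)$ with $X=X_\nu$ and $R_0=\nu$. We pass to subsequences without further mention.

\medskip\noindent\textbf{Step 1. Rescaling.}
Put $r_\nu=\rho_{S_\nu}(z_\nu)$ and use the variable $\zeta=(z-z_\nu)/r_\nu$. A subscript $\nu$ indicates that a function is written in this variable, and $\rho_\nu$ stands for $\rho_{S_\nu}/r_\nu$. By assumption,
\begin{equation}\label{maxnu}
\Psi_\nu(\zeta)\le\Psi_\nu(0)\qquad\text{if }|\zeta|<\nu\text{ and }\rho_\nu(\zeta)>0 .
\end{equation}
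The functions $\rho_\nu$ converge locally uniformly to a $1$-Lipschitz function $\rho^*$ with $\rho^*(0)=1$. Let $\Omega$ be the component of $\{\rho^*>0\}$ containing $0$. Then $\rho^*\le\dist(\cdot,\partial\Omega)$ on $\Omega$.

For large $\nu$, a given compact subset of $\Omega$ contains no point of the rescaled set $S_\nu$, and it contains a bounded number of zeros of $\Pi_\nu$. So the zero divisors of the factors of $\Pi_\nu$ converge on $\Omega$. Let $P$ be the union of the supports of their limits. It is discrete in $\Omega$.

For $c\in\mathcal C$, the function $c_\nu$ omits $X_\nu$ on compact subsets of $\Omega$ when $\nu$ is large. By Montel's theorem it converges. By Hurwitz's theorem a nonconstant limit would omit a dense set, which is impossible. Hence \emph{each $c_\nu$ tends to a constant}, possibly $\infty$.

\medskip\noindent\textbf{Step 2. The ladder.}
Let $E,E'\in\cH_m$ be distinct. On compact subsets of $\Omega\setminus P$, the quotient $E_\nu/E'_\nu$ eventually omits $0$, $1$ and $\infty$. It therefore converges there to $0$, to $\infty$, or to a zero-free holomorphic function. In the last case the limit is meromorphic in $\Omega$, and its divisor is the limit of the divisors. To see this near a point of $P$, remove the zeros and poles by monic polynomials and apply the maximum principle to the remaining factor and to its reciprocal.

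We say that $E$ and $E'$ lie on the same \emph{rung} in the last case, and that $E$ lies on a lower rung if the limit is $0$. Number the rungs $a=1,2,\ldots$ from the bottom. Let $V_{a,i}$ be the span of the elements of $\cH_i$ on the rungs $1,\ldots,a$, with $V_{0,i}=0$. On rung $a$ choose an element $E_a$. Choose also a holomorphic function $\psi_a$ on $\Omega$ whose divisor is the limit of the divisors of $E_{a,\nu}$. Then
\[
\phi_a(E)=\psi_a\lim_{\nu\to\infty}E_\nu/E_{a,\nu}
\]
defines a linear map from $V_{a,m}$ to the holomorphic functions on $\Omega$. It vanishes on $V_{a-1,m}$. For $E$ on rung $a$, the function $g_E=\phi_a(E)$ is not identically zero. In particular the spaces $V_{a,m}$ increase strictly with $a$, so there are at most $M$ rungs.

The basic property of the ladder is
\begin{equation}\label{rank}
\dim\phi_a(V_{a,m})\le n+1 .
\end{equation}
Indeed, take $n+2$ elements on rung $a$, and divide their relation by the coefficient which is largest at $z_\nu$. By Step 1, its coefficients tend to finite constants, one of which is $1$. So the corresponding functions $g_E$ are linearly dependent over $\C$.

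Call $i\in\{0,\ldots,m-1\}$ \emph{stable} if $V_{a,i}=V_{a,i+1}$ for all $a$. The sum $\sum_a\dim V_{a,i}$ is nondecreasing in $i$ and at most $M^2$. Hence at most $M^2$ indices are not stable.

\medskip\noindent\textbf{Step 3. The limit of \eqref{maxnu}.}
Let $\pi:\{|w|<R\}\to\Omega$ be the universal covering, with $\pi(0)=0$ and $R\in\{1,\infty\}$. If $\Omega=\C$ we take the identity. For the rest of this proof, $\av{u}_t$ is the mean of $u\circ\pi$ over $|w|=t$. We consider only circles that avoid $\pi^{-1}(P)$. Fix one such radius $t_0$ and let $t\ge t_0$. Put
\[
\Lambda_a=\max_{E\text{ on rung }a}\log|g_E|,\qquad \tau_a(t)=\av{\Lambda_a}_t,\qquad \tau=\sum_a\tau_a .
\]
Multiplying $\psi_a$ by a constant, we arrange that $\tau_a(t_0)\ge2$.

For given $a$ and $i$, let $G=V_{a,i}/V_{a-1,i}$. For $\zeta\in\Omega\setminus P$, let $G_x(\zeta)\subset G$ be spanned by the images of those $E\in\cH_i$ on rung $a$ for which $\log|g_E(\zeta)|\le x$. If $\dim V_{a-1,i}<k\le\dim V_{a,i}$, we say that $(k,i)$ \emph{belongs to rung $a$}, and we put
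\[
\lambda^*_{k,i}(\zeta)=\min\{x:\dim G_x(\zeta)\ge k-\dim V_{a-1,i}\}.
\]

Fix $t$. Removing the zeros of $E_{a,\nu}\circ\pi$ and $\psi_a\circ\pi$ by monic polynomials, we obtain harmonic functions $h_{a,\nu}$ near $|w|\le t$ such that
\[
\log|E_\nu\circ\pi|-h_{a,\nu}\to\log|g_E\circ\pi|
\]
for all $E$ on rung $a$, locally uniformly off $\pi^{-1}(P)$. On $|w|=t$, for large $\nu$, every element of a lower rung is smaller than every element of a higher rung. Therefore, if $(k,i)$ belongs to rung $a$,
\[
\av{\lambda_k(\cH_i)_\nu}_t=h_{a,\nu}(0)+\av{\lambda^*_{k,i}}_t+o(1).
\]
Moreover, $\lambda_k(\cH_i)_\nu$ is at most the maximum of $\log|E_\nu|$ over the rungs $1,\ldots,a$, and this maximum is subharmonic. Averaging it over $|w|=t_0$ gives
\[
\lambda_k(\cH_i)_\nu(0)\le h_{a,\nu}(0)+\tau_a(t_0)+o(1).
\]

Let $n^*(s)$ be the mass in $|w|<s$ of the limit of the zero divisors of $\Pi_\nu\circ\pi$, and put $N^*(t)=\int_{t_0}^tn^*(s)\,ds/s$. By Jensen's formula,
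\[
\av{\log|\Pi_\nu|}_t-\log|\Pi_\nu(0)|\ge N^*(t)-o(1).
\]
The last two terms of $\Psi_\nu$ are harmonic on compact subsets of $\Omega$ for large $\nu$. Now average \eqref{maxnu} over $\zeta=\pi(w)$, $|w|=t$, and let $\nu\to\infty$. The numbers $h_{a,\nu}(0)$ cancel, and we obtain
\begin{equation}\label{limit}
\av{U^*}_t+\kappa'N^*(t)-\gamma\av{\log\rho^*}_t\le C,
\end{equation}
where $C$ does not depend on $t$ and
\[
U^*=\frac1m\sum_{i=0}^{m-1}\sum_{k=1}^M\lambda^*_{k,i}+\kappa\sum_{k=1}^MB^k\lambda^*_{k,m}.
\]

\medskip\noindent\textbf{Step 4. Estimates on each rung.}
Let $t$ be regular for the function $\tau$ of Step 3. Implied constants do not depend on $t$.

Apply Lemma \ref{wr} to the set $\cG$ of all $g_E\circ\pi$ with $E$ on rung $a$. By \eqref{rank}, its span has dimension $d\le n+1$. The function of least modulus at a point can be completed to a basis, so $\Theta_\cG\le\min_E\log|g_E|+(d-1)\Lambda_a$. Hence, whenever $(k,i)$ belongs to rung $a$,
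\begin{equation}\label{crude}
\av{\lambda^*_{k,i}}_t\ge\av{\min_E\log|g_E|}_t\ge-c_n(\tau_a+\ell)-O(\log\sigma).
\end{equation}

For $k_a=\dim V_{a,m}$ we have $\lambda^*_{k_a,m}=\Lambda_a+O(1)$, because every $g_E$ on rung $a$ is a linear combination of those coming from any spanning subset. Also $c_n\sum_{k<k_a}B^k\le\frac12B^{k_a}$. By \eqref{crude}, rung $a$ contributes at least $\frac12B^{k_a}(\tau_a-\ell)-O(\log\sigma)$ to the mean of $\sum_kB^k\lambda^*_{k,m}$. Since $B\ge3$, summation gives
\begin{equation}\label{gain}
\sum_{k=1}^MB^k\av{\lambda^*_{k,m}}_t\ge\tau-B^M\ell-O(\log\sigma).
\end{equation}

We claim that for every stable $i$,
\begin{equation}\label{sharp}
\sum_{k=1}^M\av{\lambda^*_{k,i}}_t\ge-\tfrac12nM\ell-O(\log\sigma).
\end{equation}
Fix $a$ with $G=V_{a,i}/V_{a-1,i}\ne0$. The map $\phi_a$ descends to $G$. For a subspace $W\subset G$ put
\[
I(W)=\Bigl\langle\int_{-\infty}^{\Lambda_a}\dim(W\cap G_x)\,dx\Bigr\rangle_t .
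\]
The contribution of rung $a$ to the left side of \eqref{sharp} equals $\tau_a\dim G-I(G)$.

The preimages in $\cL$ of $0$, $G_x$ and $G$ are spans of subsets of $\cH_i$. So the $i$-type of a subspace of $\cL$ determines whether it is the preimage of some $W\subset G$, and it then determines $\dim W$ and $I(W)$. Consequently
\[
\mu=\max_{W\ne0}\frac{I(W)}{\dim W}
\]
is attained by a subspace $W$ whose preimage is one of the subspaces chosen in Section \ref{sec:setup}. This preimage contains an element $E\in\cH_{i+1}$ outside $V_{a-1,i}$. By stability $E\notin V_{a-1,i+1}$, so $E$ is not on a rung below $a$. As $E\in V_{a,i}$, it lies on rung $a$. Therefore $\phi_a(W)\ne0$. Put $d=\dim\phi_a(W)$, so that $1\le d\le n+1$.

With $W_0=W\cap\ker\phi_a$, the maximality of $\mu$ gives
\begin{equation}\label{slope}
\Bigl\langle\int_{-\infty}^{\Lambda_a}\dim\phi_a(W\cap G_x)\,dx\Bigr\rangle_t=I(W)-I(W_0)\ge\mu d .
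\end{equation}
At each point $\zeta$, the spaces $\phi_a(W\cap G_x(\zeta))$ increase with $x$ from $0$ to $\phi_a(W)$. Let $x_1\le\cdots\le x_d$ be the values of $x$ at which the dimension jumps, repeated according to the size of the jump. Choose $v_l\in W\cap G_{x_l}(\zeta)$ such that the $\phi_a(v_l)$ form a basis of $\phi_a(W)$. This choice can be made to depend only on $W$ and on the ordering of the numbers $|g_E(\zeta)|$. Thus only finitely many bases occur as $\zeta$ and $t$ vary, and
\[
\log|\phi_a(v_l)(\zeta)|\le x_l+O(1)
\]
uniformly. By \eqref{slope}, the mean of $x_1+\cdots+x_d$ is at most $d(\tau_a-\mu)$. Lemma \ref{wr}, applied to the union of these bases of $\phi_a(W)$, yields
\[
d(\tau_a-\mu)\ge-\binom d2\ell-O(\log\sigma).
\]
Since $d-1\le n$ and $I(G)\le\mu\dim G$, we get
\[
\tau_a\dim G-I(G)\ge-\tfrac12n\,\ell\dim G-O(\log\sigma).
\]
Summing over $a$ proves \eqref{sharp}.

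We now use \eqref{sharp} for the stable indices, \eqref{crude} for the other indices, of which there are at most $M^2$, and \eqref{gain}. As $c_nM^3/m\le\kappa/2$ and $\gamma>\frac12nM+\kappa(B^M+2)$, we find
\[
\av{U^*}_t\ge\tfrac12\kappa\tau-(\gamma-\kappa)\ell-O(\log\sigma).
\]
Together with \eqref{limit}, this shows that along a sequence $t\to R$,
\begin{equation}\label{final}
\tfrac12\kappa\tau-(\gamma-\kappa)\ell+\kappa'N^*-\gamma\av{\log\rho^*}_t\le O(\log\sigma).
\end{equation}

\medskip\noindent\textbf{Step 5. The three possible domains.}
Suppose first that $\C\setminus\Omega$ has at least two points. Then $R=1$, and Schwarz's lemma gives
\[
\rho^*(\pi(w))\le\dist(\pi(w),\partial\Omega)\le(1-|w|^2)|\pi'(w)| .
\]
Since $\log|\pi'|$ is harmonic, $-\av{\log\rho^*}_t\ge\ell(t)-O(1)$. So \eqref{final} gives $\frac12\kappa\sigma\le O(\log\sigma)$. This is impossible, because $\sigma\to\infty$.

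Suppose next that $\Omega=\C$. For large $\nu$, the disk $|\zeta|\le1$ contains no point of the rescaled set $S_\nu$, so it contains at least $k_0$ zeros of $\Pi_\nu$. Hence $N^*(t)\ge k_0\log t-O(1)$. Also $\rho^*\le1+|\zeta|$ and $\ell=0$. Now \eqref{final} gives
\[
\tfrac12\kappa\tau+(\kappa'k_0-\gamma)\log t\le O(\log\tau),
\]
which contradicts $\kappa'k_0>\gamma$.

Finally, let $\Omega=\C\setminus\{\zeta_0\}$. Then $R=\infty$, $\rho^*\le|\zeta-\zeta_0|$, and $\log|\pi-\zeta_0|$ is harmonic. By \eqref{final}, both $\tau$ and $N^*$ are bounded. Hence $P$ is empty. Moreover, the quotients $g_E/g_{E'}$ on each rung are constant, because their lifts to the plane have bounded characteristic. It follows that
\[
U_\nu=\sum_a\alpha_a\log|E_{a,\nu}|+\kappa'\log|\Pi_\nu|+O(1),\qquad\alpha_a\in Q^{-1}\mathbb Z .
\]
This holds on each compact subset of $\Omega$ for large $\nu$, with a bound $O(1)$ that is independent of the compact set.

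Thus $\Psi_\nu=H_\nu-\gamma\log\rho_\nu+O(1)$, where $H_\nu$ is harmonic on annuli around $\zeta_0$ that exhaust $\Omega$. By the argument principle, the flux of $H_\nu$ across a circle around $\zeta_0$ belongs to $2\pi Q^{-1}\mathbb Z$. By \eqref{maxnu}, the harmonic functions
\[
H_\nu(\zeta)-H_\nu(0)-\gamma\log|\zeta-\zeta_0|
\]
are eventually bounded above on each compact set, by a constant independent of that set. Their value at $0$ does not depend on $\nu$. By Harnack's theorem they converge to a harmonic function on $\Omega$ which is bounded above, and therefore constant. So their fluxes tend to $0$. But these fluxes lie in $2\pi(Q^{-1}\mathbb Z-\gamma)$, and $\gamma$ is irrational. This contradiction proves Proposition \ref{maxp}.\qed

\subsection{From the maximum principle to \eqref{formsineq}}

Take $X$ and $R_0$ from Proposition \ref{maxp}, and write $\omega=\omega_\cH$. Let $e(p)\ge0$ be the largest order of a pole at $p$ of an element of $L$. Put
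\[
S_1=\{p:\omega(p)>\tfrac12nM\},\qquad
S_2=\{p:e(p)>0\}\cup\bigcup_{c\in\mathcal C}c^{-1}(X).
\]
Every point of $S_1$ is a zero of an element of $\cH$. By \eqref{basic} and the first main theorem,
\begin{equation}\label{counts}
N(r,1_{S_1})\le(|\cH|+o(1))T(r),\qquad N(r,e+1_{S_2})=o(T(r)).
\end{equation}
Let $\Sigma$ consist of $S_2$ and the zeros of the factors of $\Pi$.

\medskip\noindent\textbf{Choice of the radius.}
Enumerate $\Sigma$ as $p_1,p_2,\ldots$ in order of increasing modulus. Discard all $r$ with $\bigl|r-|p_k|\bigr|<k^{-2}$ for some $k$, and all $r$ with $T(r+1/T(r))>2T(r)$. By Borel's lemma, the discarded set has finite measure.

Let $r$ be large and not discarded, and put $y=rT(r)$. There is a constant $C_1$, independent of $r$, for which the following hold.
\begin{enumerate}
\item[(i)] The factors of $\Pi$ have altogether at most $y^{C_1}$ zeros in $|z|\le r$.
\item[(ii)] The annulus $\bigl||z|-r\bigr|\le y^{-C_1}$ does not meet $\Sigma$.
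\item[(iii)] On this annulus, $\bigl|\nabla\log|E/f_0|\bigr|\le y^{C_1}$ for each factor $E$ of $\Pi$.
\end{enumerate}
Indeed, by \eqref{basic} and \eqref{counts}, the number of zeros and poles of the factors, and of points of $S_2$, in $|z|\le r+1/(2T(r))$ is bounded by a power of $y$. This gives (i) and (ii). The differentiated Poisson--Jensen formula for $E/f_0$ in that disk then gives (iii), after $C_1$ is increased.

Put $\delta=y^{-C_2}$, where $C_2$ is a sufficiently large constant. Choose a finite set $S_3\subset\{|z|\le r-\delta\}\setminus\Sigma$ such that
\begin{equation}\label{net}
\dist(z,S_3)\le(r-|z|)/R_0\quad\text{for }|z|\le r-\delta,\qquad N(r,1_{S_3})=O(\log y).
\end{equation}
To do this, take $O(2^k)$ evenly spread points in each of the $O(\log y)$ regions $2^{-k-1}r\le r-|z|\le2^{-k}r$. Each point has weight $O(2^{-k})$ in the counting function if $k\ge1$, and weight at most $\log r$ if $k=0$.

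\medskip\noindent\textbf{The function $\Psi$.}
Let $S=(S_1\cup S_2\cup S_3)\cap\{|z|<r\}$ and $\rho=\rho_S$. For $p\in S$ put
\[
Z(p)=\omega(p)-\gamma_1-B^{M+1}e(p),\qquad
G_r(z,p)=\log\frac{|r^2-\bar pz|}{r|z-p|}.
\]
Let $h$ be the Poisson integral of the values of $U$ on $|z|=r$. On $|z|\le r$ consider
\[
\Psi=U-\gamma\log\rho+\sum_{p\in S}Z(p)G_r(\cdot,p)-h .
\]
This function is of the form treated in Proposition \ref{maxp}.

Near a zero $p$ of $\rho$ we have $\rho(z)=|z-p|$. If $p\in S$, then $\Theta_{\cH_i}\le\Theta_\cH$ and \eqref{U} give
\[
U\le\bigl(\omega(p)-B^{M+1}e(p)\bigr)\log|z-p|+O(1),
\]
so that $\Psi\le(\gamma_1-\gamma)\log|z-p|+O(1)$. If $p\notin S$, then $\Pi$ vanishes at $p$ to order at least $k_0$, and $\Psi\le(\kappa'k_0-\gamma)\log|z-p|+O(1)$. In both cases $\Psi\to-\infty$ at $p$.

Hence $\Psi$ is upper semicontinuous on the closed disk. It attains its maximum at a point $z_0$ with $\rho(z_0)>0$ and $\Pi(z_0)\ne0$. By \eqref{net} and Proposition \ref{maxp}, we must have $|z_0|>r-\delta$.

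\medskip\noindent\textbf{The boundary layer.}
We estimate $\Psi(z)$ for $r-\delta\le|z|\le r$. We can write $U=\alpha\log|f_0|+U_1$, where $\alpha>0$ is a constant and $U_1$ is obtained from the functions $\log|E/f_0|$ by sums, maxima and minima. By (iii), $U_1$ is $O(y^{C_1})$-Lipschitz on the annulus. The mean distance from $z$ to a boundary point, with respect to the Poisson kernel at $z$, is at most $(r^2-|z|^2)^{1/2}$. Since $\log|f_0|$ is subharmonic, it follows that
\[
U(z)-h(z)\le O\bigl(y^{C_1}\sqrt{r\delta}\bigr)\le1 .
\]

The points with $Z(p)>0$ belong to $S_1$. For them, (ii) gives
\[
G_r(z,p)\le\log\Bigl(1+\frac{2\delta}{|z-p|}\Bigr)\le4\delta y^{C_1}.
\]
By (i), they contribute at most $4\delta y^{2C_1}\le1$ to $\Psi(z)$. All the other terms $Z(p)G_r(z,p)$ are nonpositive.

If $\rho(z)\ge\delta$, then $-\gamma\log\rho(z)\le\gamma\log(1/\delta)$. Otherwise (ii) shows that $\rho(z)=|z-p|$ for some $p\in S_3$. Then $Z(p)=-\gamma_1<-\gamma$, and
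\[
-\gamma\log\rho(z)+Z(p)G_r(z,p)\le-\gamma\log\frac{|r^2-\bar pz|}{r}\le\gamma\log\frac1\delta .
\]
Thus $\Psi(z_0)\le\gamma\log(1/\delta)+2$, and so $\Psi\le O(\log y)$ on the whole disk.

\medskip\noindent\textbf{Conclusion.}
Average this inequality over $|z|=1$. There $\rho\le2r$, the mean of $U$ is a constant, and the mean of $h$ is $\av{U}_r$. Extending $Z$ by zero off $S$, we obtain
\[
N(r,Z)\le\av{U}_r+O(\log y)\le\av{\Theta_\cH}_r+\bigl(\kappa B^{M+1}+o(1)\bigr)T(r).
\]
On the other hand $\omega\ge-Me$. So \eqref{counts} and \eqref{net} give
\[
N(r,Z)\ge N\bigl(r,(\omega-\tfrac12nM)^+\bigr)-\bigl(\kappa(B^M+3)|\cH|+o(1)\bigr)T(r).
\]
The numbers $B$, $M$ and $|\cH|$ do not depend on $\kappa$. Taking $\kappa$ small proves Theorem \ref{forms}.\qed

\section{Proof of Theorem \ref{main}}\label{sec:main}

Let $L_p$ be the complex span of the monomials of degree at most $p$ in the $a_{jk}$. Its dimension grows at most polynomially in $p$. Given $\eta>0$, we can therefore choose $p$ such that $s=\dim L_p$ and $s'=\dim L_{p+1}$ satisfy $s'\le(1+\eta)s$. Take $L=L_{p+1}$ in Theorem \ref{forms}. By nondegeneracy, $M=(n+1)s'$, so that $\frac12nM=c_ns'$.

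Let $b_1,\ldots,b_s$ be a basis of $L_p$. Below, $J$ runs through the subsets of $\{1,\ldots,q\}$ with $n+1$ elements. For each $J$, the functions $F_j$, $j\in J$, are linearly independent over $\cK$. Hence the products $b_lF_j$, $1\le l\le s$, $j\in J$, are linearly independent elements of $\cL$. Complete them to a basis of $\cL$, and let $\cH$ be the union of these bases.

We write $\psi$ for any nonnegative function with $\av{\psi}_r=o(T(r))$, and $\chi$ for any nonnegative function with $N(r,\chi)=o(T(r))$. They may change from one occurrence to the next. Every $E\in\cH$ satisfies $\log|E|\le\log\|f\|+\psi$ and $\ord E\ge-\chi$. Therefore
\begin{align*}
\Theta_\cH&\le s\min_J\sum_{j\in J}\log|F_j|+(n+1)(s'-s)\log\|f\|+\psi,\\
\omega_\cH&\ge s\max_J\sum_{j\in J}\ord F_j-\chi .
\end{align*}

By general position, each $f_k$ is a $\cK$-linear combination of the $F_j$, $j\in J$. This gives, for every $J$,
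\[
\max_{j\in J}\log|F_j|\ge\log\|f\|-\psi,\qquad\min_{j\in J}\ord F_j\le\chi .
\]
Put $F=F_1\cdots F_q$. At a given point, apply the first inequality to the $n+1$ smallest values $|F_j|$, and the second to the $n+1$ largest orders. We get
\begin{align*}
\min_J\sum_{j\in J}\log|F_j|&\le\log|F|-(q-n-1)\log\|f\|+\psi,\\
\max_J\sum_{j\in J}\ord F_j&\ge\ord F-\chi .
\end{align*}
With $d=\ord^+F$, which takes integer values, it follows that
\[
(\omega_\cH-c_ns')^+\ge s(d-c_n)^+-c_n(s'-s)d-\chi .
\]
Also $\av{\log|F|}_r\le N(r,d)+O(1)$ and $N(r,d)\le(q+o(1))T(r)$. Insert these estimates in \eqref{formsineq}, with $\eta$ in place of $\varepsilon$, and divide by $s$. Outside a set of finite measure,
\[
N\bigl(r,(d-c_n)^+\bigr)\le N(r,d)-(q-n-1)T(r)+\eta\,(n+3+c_nq)\,T(r).
\]
Since $d-(d-c_n)^+=\min(d,c_n)$ and $\eta$ is arbitrary, \eqref{smt} follows.\qed

\section{Some examples}\label{sec:ex}

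\subsection{Meromorphic functions}

Let $n=1$ and $g=f_1/f_0$, and let $b_1,\ldots,b_q$ be distinct small functions. Take $F_j=f_1-b_jf_0$. Nondegeneracy holds because $g$ is not small. As $c_1=1$, Corollary \ref{cor} gives
\[
(q-2-\varepsilon)T(r,g)\le\sum_{j=1}^qN^{[1]}(r,g-b_j)
\]
outside a set of finite measure. This is the theorem of \cite{Yam} for transcendental meromorphic functions in the plane.

\subsection{Exponential curves}

Let $f=(1,e^z,\ldots,e^{nz})$. Take the $n+1$ coordinate hyperplanes and $q-n-1$ further hyperplanes with polynomial coefficients, all in general position. The first $n+1$ forms have no zeros. By \eqref{basic}, the right side of \eqref{smt} is at most $(q-n-1+o(1))T(r)$. So the coefficient in Theorem \ref{main} is optimal for all $n$ and $q$.

For $n=2$ the level in \eqref{smt} is optimal as well. Put $u=e^z$ and
\[
f=\bigl(u^3,\ (1-u)^3,\ 3u(1-u)\bigr),
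\]
and take the four forms $f_0$, $f_1$, $f_2$ and $f_0+f_1+f_2=1$. Then $T(r)=3r/\pi+O(1)$. The product of the forms vanishes only on $2\pi i\mathbb Z$, to order $4$. Its counting function at level $k\le4$ is $kr/\pi+O(\log r)$. Hence $c_2=3$ cannot be replaced by a smaller number in \eqref{smt}.

\subsection{Forms with multiple zeros}

In the setting of Theorem \ref{main}, suppose that all zeros of $F_j$ have multiplicity at least $m_j$. Then $N^{[c_n]}(r,F_j)\le(c_n/m_j+o(1))T(r)$, and Corollary \ref{cor} gives
\[
\sum_{j=1}^q\Bigl(1-\frac{n(n+1)}{2m_j}\Bigr)\le n+1 .
\]
For instance, a nondegenerate transcendental plane curve is ramified to order at least $4$ over at most $12$ moving lines in general position. In this situation \eqref{TQ} gives no bound on the number of lines.

\begin{thebibliography}{99}

\bibitem{Ahl} L.V. Ahlfors, An extension of Schwarz's lemma, Trans. Amer. Math. Soc. 43 (1938), 359--364.

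\bibitem{BM} W.D. Brownawell and D.W. Masser, Vanishing sums in function fields, Math. Proc. Cambridge Philos. Soc. 100 (1986), 427--434.

\bibitem{Car} H. Cartan, Sur les z\'eros des combinaisons lin\'eaires de $p$ fonctions holomorphes donn\'ees, Mathematica (Cluj) 7 (1933), 5--31.

\bibitem{CY} W. Cherry and Z. Ye, \emph{Nevanlinna's Theory of Value Distribution}, Springer, Berlin, 2001.

\bibitem{DT} G. Dethloff and T.V. Tan, A second main theorem for moving hypersurface targets, Houston J. Math. 37 (2011), 79--111.

\bibitem{Ere} A. Eremenko, A conjecture about families of subharmonic functions, note, Purdue University, 2015.

\bibitem{ES} A. Eremenko and M. Sodin, The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory, St. Petersburg Math. J. 3 (1992), 109--136.

\bibitem{FW} G. Faltings and G. W\"ustholz, Diophantine approximations on projective spaces, Invent. Math. 116 (1994), 109--138.

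\bibitem{FVZ} G. Filipuk, W. Van Assche and L. Zhang, Ladder operators and differential equations for multiple orthogonal polynomials, J. Phys. A 46 (2013), 205204.

\bibitem{GG} A.A. Gol'dberg and V.A. Grinshtein, The logarithmic derivative of a meromorphic function, Math. Notes 19 (1976), 320--323.

\bibitem{Hay} W.K. Hayman, \emph{Meromorphic Functions}, Clarendon Press, Oxford, 1964.

\bibitem{MRS} A. Mart\'{\i}nez-Finkelshtein, E.A. Rakhmanov and S.P. Suetin, Asymptotics of type I Hermite--Pad\'e polynomials for semiclassical functions, arXiv:1502.01202.

\bibitem{Osg} C.F. Osgood, Sometimes effective Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better, J. Number Theory 21 (1985), 347--389.

\bibitem{RS} M. Ru and W. Stoll, The second main theorem for moving targets, J. Geom. Anal. 1 (1991), 99--138.

\bibitem{RW} M. Ru and J.T.-Y. Wang, Truncated second main theorem with moving targets, Trans. Amer. Math. Soc. 356 (2004), 557--571.

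\bibitem{Ste} N. Steinmetz, Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes, J. Reine Angew. Math. 368 (1986), 134--141.

\bibitem{TQ} D.D. Thai and S.D. Quang, Uniqueness problem with truncated multiplicities of meromorphic mappings in several complex variables for moving targets, Internat. J. Math. 16 (2005), 903--939.

\bibitem{Voj} P. Vojta, On Cartan's theorem and Cartan's conjecture, Amer. J. Math. 119 (1997), 1--17.

\bibitem{Vol} J.F. Voloch, Diagonal equations over function fields, Bol. Soc. Brasil. Mat. 16 (1985), 29--39.

\bibitem{Yam} K. Yamanoi, The second main theorem for small functions and related problems, Acta Math. 192 (2004), 225--294.

\bibitem{Zal} L. Zalcman, A heuristic principle in complex function theory, Amer. Math. Monthly 82 (1975), 813--817.

\end{thebibliography}

\end{document}
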